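\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,geometry,enumitem,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\es}{\mathbf e_s}
\newcommand{\et}{\mathbf e_\theta}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Runge approximation for the $p$-Laplace equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Runge's approximation theorem for the $p$-Laplace equation, for every $1<p<\infty$ and in every dimension $d\ge2$, under the same topological condition as for harmonic functions. In particular, every $p$-harmonic function in a ball is a locally uniform limit of entire $p$-harmonic functions. The result extends to $-\Delta_pu=f$ and shows that this equation is solvable in any open set, for any continuous $f$, without growth conditions. Unique continuation is not used.
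\end{abstract}

\tableofcontents

\section{Introduction}

We study the equation
\begin{equation}\label{eq:main}
-\Delta_pu:=-\dv\big(|\nabla u|^{p-2}\nabla u\big)=f\quad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^d$ is open, $d\ge2$ and $1<p<\infty$. Solutions with $f=0$ are called $p$-harmonic. Our question is Runge's: can a solution that is only defined near a compact set $K\subset\Omega$ be approximated on $K$ by solutions defined in the whole of $\Omega$?

For $p=2$ the answer is positive as soon as $K$ has no hole in $\Omega$. This goes back to \cite{Runge,Walsh}. It was extended to linear elliptic equations in \cite{Lax,Malgrange}, where it appears as the dual form of unique continuation. It implies the solvability of the Poisson equation in any open set, and it is a basic tool for inverse problems \cite{KohnV}.

The classical proofs superpose fundamental solutions or use the Hahn--Banach theorem, and neither is possible when $p\ne2$. Moreover, unique continuation for $p$-harmonic functions is known in the plane \cite{Manfredi} but remains open for $d\ge3$, see \cite{Lindqvist} and the recent discussions in \cite{Mercuri,Zhang}. To the best of our knowledge, the Runge property has been open for every $p\neq2$, even for two concentric discs. Work on inverse problems for the $p$-Laplacian has relied instead on the exponential solutions of Wolff \cite{Wolff,SZ,BHKS}, or on linearization at solutions without critical points \cite{CF}; see \cite{Inv26} for the latest uniqueness theorem. The linear Runge theorem applies to such a linearization, but it only describes infinitesimal variations of one global solution. The non-linear Runge theorem for minimal surfaces \cite{AL} rests on a holomorphic representation, which has no counterpart here. Finally, the existence results for \eqref{eq:main} in $\R^d$ that we know of either restrict the growth of $f$ \cite{PV} or add an absorption term \cite{BGV}.

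\medskip

We prove here the Runge property for all $p\ne2$ and $d\geq2$. The main idea comes from the work of Wolf \cite{Wolf} on periodic homogenization with a local defect. There, the solution is written as an oscillating solution $W$ plus a perturbation $w$. After the equation of $W$ has been subtracted, $w$ is controlled by the energy
\begin{equation}\label{eq:energy}
\int|\nabla w|^p+|\nabla W|^{p-2}|\nabla w|^2\qquad(p>2).
\end{equation}
When $\nabla W$ does not vanish, $w$ also solves the equation linearized at $W$ up to a quadratic remainder. In \cite{Wolf} the background $W$ is imposed by the medium. We choose it instead, so that $|\nabla W|$ is exponentially large inside a given ball. By \eqref{eq:energy}, the ball then behaves for $w$ like a very good conductor if $p>2$. It behaves like an insulator if $p<2$. We show that it transmits along its radii any prescribed potential in the first case, and any prescribed flux in the second. This allows a solution to be continued, approximately, into the ball.

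The other ingredients have known ancestors. Our background is a separable solution of the type studied in \cite{Krol,KV}, which looks at high frequency like Wolff's solution. Our barriers contain correctors, as in the perturbed test function method \cite{Evans}. Steering a non-linear equation by means of a large auxiliary solution is in the spirit of Coron's return method \cite{Coron}. The last step is Runge's pole pushing.

\medskip

Section~\ref{sec:results} contains the statements. The background is built in Section~\ref{sec:back} and perturbed in Section~\ref{sec:pert}. In Section~\ref{sec:fill} we continue a solution into a ball. The main theorem is proved in Section~\ref{sec:push} and its consequences in Section~\ref{sec:cons}. Appendix~\ref{sec:app} lists the classical results and the inequalities that we use.

\section{Main results}\label{sec:results}

\subsection{Notations}

We set $J(\xi):=|\xi|^{p-2}\xi$ and $p':=p/(p-1)$. Balls $B(x,r)$ are open, $B_r:=B(0,r)$ and $\Sp:=\partial B_1$. A \emph{solution} in an open set $V\subset\Omega$ is a function $u\in W^{1,p}_\loc(V)$ that satisfies $-\Delta_pu=f$ in the sense of distributions. A solution \emph{near} a compact set is a solution in some open neighbourhood of that set. If $f$ is locally bounded, solutions are of class $C^1$ (Theorem~\ref{th:reg}). For $K\subset\Omega$ compact, we put
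\[
\|v\|_K:=\sup_K\big(|v|+|\nabla v|\big)\ \text{ if }f\in L^\infty_\loc(\Omega),\qquad
\|v\|_K:=\Big(\int_K|v|^p+|\nabla v|^p\Big)^{1/p}\ \text{ otherwise}.
\]

\subsection{Results in the non-linear case}

The case $p=2$ being classical, we assume throughout that $p\neq2$. We use two assumptions.

\medskip
\textbf{(A1) Either $p>2$ and $f\in W^{-1,p'}_\loc(\Omega)$, or $1<p<2$ and $f$ is continuous in $\Omega$.}

\medskip
\textbf{(A2) No connected component of $\Omega\setminus K$ is relatively compact in $\Omega$.}
\medskip

Note that (A1) holds for all $p\ne2$ when $f$ is continuous, and in particular when $f=0$.

\begin{theorem}[Runge approximation]\label{th:runge}
Let $K\subset\Omega$ be compact and assume (A1)--(A2). For every solution $u$ near $K$ and every $\varepsilon>0$, there exists a solution $v$ in $\Omega$ such that $\|v-u\|_K<\varepsilon$.
\end{theorem}

This leads to a complete description of the pairs of open sets that have the Runge property.

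\begin{theorem}\label{th:pairs}
Let $V\subset\Omega$ be open. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item Every $p$-harmonic function in $V$ is a limit in $C^1_\loc(V)$ of $p$-harmonic functions in $\Omega$.
\item The set $\Omega\setminus V$ has no compact connected component.
\end{enumerate}
\end{theorem}

We state two further consequences. In the first one, nothing is assumed on $\partial\Omega$, nor on the behaviour of $f$ near $\partial\Omega$ or at infinity.

\begin{corollary}\label{cor:solv}
Under (A1), Equation~\eqref{eq:main} has a solution in $\Omega$.
\end{corollary}

\begin{corollary}\label{cor:patch}
Let $\Omega$ be a smooth bounded domain such that $\R^d\setminus\overline\Omega$ is connected, and let $\Gamma\subset\partial\Omega$ be non-empty and relatively open. Let $K\subset\Omega$ be compact with $\Omega\setminus K$ connected. Then every $p$-harmonic function near $K$ is a uniform limit on $K$ of $p$-harmonic functions in $W^{1,p}(\Omega)$ whose boundary values are supported in $\Gamma$.
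\end{corollary}

All the analysis needed for Theorem~\ref{th:runge} is contained in the next statement. It says that a ball on which the equation fails can be traded for a thin neighbourhood of one of its diameters.

\begin{proposition}\label{prop:fill}
Assume (A1). Let $B\Subset\Omega$ be a ball and let $D\Subset\Omega$ be an open set such that $\overline D$ is disjoint from some closed diameter of $B$. If $u$ is a solution near $\overline D\setminus B$, then $u$ is a limit in $W^{1,p}(D\setminus\overline B)$ of solutions in $D$.
\end{proposition}

\subsection{Comments on the Assumptions}

\paragraph{On Assumption (A1).} For $p>2$, a source located in the conducting ball has a negligible effect outside it, so that $f$ may be rough. For $p<2$, it contributes to the flux through the sphere and has to be compensated. We do this with pointwise barriers, which is why $f$ is taken continuous. The method requires $p\neq2$, since the weight in \eqref{eq:energy} is constant for $p=2$.

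\paragraph{On Assumption (A2).} This is the assumption of the linear theorem, and Theorem~\ref{th:pairs} shows that it cannot be dropped. The set $K$ need not be connected. For instance, one entire $p$-harmonic function can approximate two unrelated $p$-harmonic functions on two disjoint closed balls.

\section{The oscillating background}\label{sec:back}

Away from the $x_1$-axis we write
\[
x=e^{-s}(\cos\theta,\sigma\sin\theta),\qquad s\in\R,\quad\theta\in(0,\pi),\quad\sigma\in\Sp^{d-2}.
\]
Thus $s$ vanishes on $\Sp$ and increases towards the origin. When $d=2$, we have $\sigma=\pm1$ and derivatives in $\sigma$ are absent. The unit vectors $\es=-x/|x|$ and $\et$ satisfy $\nabla s=e^s\es$ and $\nabla\theta=e^s\et$, and
\begin{equation}\label{eq:div}
\dv(X\es+Y\et)=e^{ds}\partial_s\big(e^{(1-d)s}X\big)+e^s(\sin\theta)^{2-d}\partial_\theta\big((\sin\theta)^{d-2}Y\big).
\end{equation}
We fix $s_1>0$ and $\theta_0\in(0,\pi/4)$. For a large parameter $k$, we define
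\begin{gather*}
G:=\{0<s<s_1+1,\ \theta_0<\theta<\pi-\theta_0\},\qquad
G_k:=\{1/k\le s\le s_1,\ 2\theta_0\le\theta\le\pi-2\theta_0\},\\
\Sigma_k:=G_k\cap\{s\le2/k\},\qquad Z:=\Sp\cap\{2\theta_0\le\theta\le\pi-2\theta_0\}.
\end{gather*}
The positive constants $C_0,c_0$, and the $O(\cdot)$ of this section, depend only on $d,p,s_1,\theta_0$.

Let
\[
\lambda:=\frac{2(p-1)}p,\qquad\tau:=(p-2)k+p-d.
\]
We define functions $\alpha,\rho,m$ of $\theta\in[\theta_0,\pi-\theta_0]$ by
\begin{equation}\label{eq:ode}
\begin{aligned}
q\,\alpha'&=(p-1)k+b\cos\alpha, &\alpha(\pi/2)&=\lambda k\pi/2,\\
q\,\rho'/\rho&=(p-2)k\sin\alpha\cos\alpha+b\sin\alpha,&\rho(\pi/2)&=1,\\
q\,m'&=(p-2)\sin\alpha\cos\alpha,&m(\pi/2)&=0,
\end{aligned}
\end{equation}
where
\[
q:=1+(p-2)\sin^2\alpha=\frac p2+\frac{2-p}2\cos2\alpha,\qquad
b:=(p-d)\cos\alpha-(d-2)\cot\theta\,\sin\alpha.
\]
Since $q\ge\min(1,p-1)$ and $b$ is bounded, the first equation has a smooth solution on the whole interval. The other two are solved by quadrature. We set
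\[
W:=\frac1k\,e^{ks}\rho\cos\alpha,\qquad T:=s+m(\theta),\qquad\Theta:=\frac{\alpha}{\lambda k},\qquad\mu_k:=e^{-\tau m}\rho^{p-2}.
\]
The functions $T$ and $\Theta$ are corrected versions of the coordinates $s$ and $\theta$.

\begin{lemma}\label{lem:W}
For $k$ large, $W$ is $p$-harmonic in $G$ and the following estimates hold.
\begin{enumerate}[label=(\roman*)]
\item $|\log\rho|+k|m|+k|\Theta-\theta|+|(\log\mu_k)'|\le C_0$, \ $q\Theta'=\frac p2+O(1/k)$ \ and \ $(q\Theta')'=O(1)$.
\item In $G$, we have $c_0e^{ks}\le|\nabla W|\le C_0e^{ks}$, \ $k|W|+k^{-1}|\nabla^2W|\le C_0e^{ks}$ \ and
\[
|\nabla T|+|\nabla\Theta|+k^{-1}\big(|\nabla^2T|+|\nabla^2\Theta|\big)\le C_0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $q=\cos^2\alpha+(p-1)\sin^2\alpha$, the system \eqref{eq:ode} gives
\[
(\rho\cos\alpha)'=-k\rho\sin\alpha,\qquad(\rho^{p-1}\sin\alpha)'=\rho^{p-1}\big((p-1)k\cos\alpha+b\big).
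\]
The first identity shows that
\begin{equation}\label{eq:gradW}
\nabla W=e^{(k+1)s}\rho\,\nu,\qquad\nu:=\cos\alpha\,\es-\sin\alpha\,\et.
\end{equation}
The second one can be written
\begin{equation}\label{eq:fluxW}
(\sin\theta)^{2-d}\big((\sin\theta)^{d-2}\rho^{p-1}\sin\alpha\big)'=\big((p-1)k+p-d\big)\rho^{p-1}\cos\alpha.
\end{equation}
By \eqref{eq:div}, this is exactly $\dv J(\nabla W)=0$.

Next, \eqref{eq:ode} gives $(\log\rho)'=km'+O(1)$ and $\big(\frac{p-2}{2(p-1)}\sin^2\alpha\big)'=km'+O(1)$. Hence $km$ and $\log\rho$ are bounded, and $(\log\mu_k)'=-\tau m'+(p-2)(\log\rho)'=O(1)$. We also have
\[
\Big(\frac p2\alpha+\frac{2-p}4\sin2\alpha\Big)'=q\alpha'=(p-1)k+O(1).
\]
Integrating from $\pi/2$ yields $\Theta=\theta+O(1/k)$. Finally $q\Theta'=\frac p2+\frac{b\cos\alpha}{\lambda k}$ and $\alpha'=O(k)$, which completes (i). Point (ii) follows from \eqref{eq:gradW}, because $m',\Theta'=O(1)$ and $\alpha',\rho',m'',\Theta''=O(k)$.
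\end{proof}

We shall often use that $e^{kT}$ is comparable to $e^{ks}$ in $G$, and that $e^{\tau T}$ and $e^{\tau s}$ are comparable to $e^{(p-2)ks}$. The operator linearized at $W$ is
\[
\cL v:=\dv(A\nabla v),\qquad A:=J'(\nabla W)=e^{(\tau+d-2)s}\rho^{p-2}\big(\mathrm{Id}+(p-2)\,\nu\otimes\nu\big).
\]
We set $\beta:=(p-1)\rho^{p-2}/q$, so that $c_0\le\beta\le C_0$.

\begin{lemma}\label{lem:L}
\begin{enumerate}[label=(\roman*)]
\item We have $A\nabla T=e^{(\tau+d-1)s}\beta\,\es$. If $P(t,\vartheta,\sigma)$ is smooth and $v=P(T,\Theta,\sigma)$, then
\begin{equation}\label{eq:L}
e^{-(\tau+d)s}\cL v=\beta\Big(P_{tt}+\tau P_t+\frac{p^2}{4(p-1)}P_{\vartheta\vartheta}\Big)+O\Big(\frac{|P_{\vartheta\vartheta}|}k+|P_\vartheta|+|\Delta_\sigma P|\Big).
\end{equation}
\item Let $v\in C^2(\overline G)$ and $\Lambda:=|\nabla v|+k^{-1}|\nabla^2v|$. At every point where $\Lambda\le c_0e^{ks}$,
\begin{equation}\label{eq:taylor}
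|\Delta_p(W+v)-\cL v|\le C_0\,k\,e^{(p-3)ks}\Lambda^2.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\nabla T=e^s(\es+m'\et)$ and $\nabla\Theta=e^s\Theta'\et$. The definition of $m$ and the identity $(1+(p-2)\cos^2\alpha)q-(p-2)^2\sin^2\alpha\cos^2\alpha=p-1$ give
\[
A\nabla T=e^{(\tau+d-1)s}\beta\,\es,\qquad A\nabla\Theta=e^{(\tau+d-1)s}\rho^{p-2}q\Theta'\,(\et-m'\es).
\]
Therefore $A\nabla T\cdot\nabla\Theta=0$ and, by \eqref{eq:div} and Lemma~\ref{lem:W},
\begin{align*}
A\nabla T\cdot\nabla T&=e^{(\tau+d)s}\beta,\qquad\cL T=\tau e^{(\tau+d)s}\beta,\\
A\nabla\Theta\cdot\nabla\Theta&=e^{(\tau+d)s}\rho^{p-2}q\Theta'^2=e^{(\tau+d)s}\Big(\frac{p^2\beta}{4(p-1)}+O(1/k)\Big),\\
\cL\Theta&=e^{(\tau+d)s}\rho^{p-2}\Big(q\Theta'\big((\log\mu_k)'+(d-2)\cot\theta\big)+(q\Theta')'\Big)=O\big(e^{(\tau+d)s}\big).
\end{align*}
In the directions of $\sigma$, the matrix $A$ acts as a scalar that does not depend on $\sigma$. These directions contribute $e^{(\tau+d)s}\rho^{p-2}(\sin\theta)^{-2}\Delta_\sigma P$ to $\cL v$. The chain rule now gives \eqref{eq:L}.

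(ii) We choose $c_0$ so that $|\nabla v|\le\frac12|\nabla W|$. Let $R:=J(\nabla W+\nabla v)-J(\nabla W)-A\nabla v$. Then $\Delta_p(W+v)-\cL v=\dv R$, and
\[
\partial_iR=\big[J'(\nabla W+\nabla v)-J'(\nabla W)-J''(\nabla W)\nabla v\big]\partial_i\nabla W+\big[J'(\nabla W+\nabla v)-J'(\nabla W)\big]\partial_i\nabla v.
\]
By Taylor's formula and the homogeneity of $J$, this is bounded by a constant times
\[
|\nabla W|^{p-4}|\nabla v|^2|\nabla^2W|+|\nabla W|^{p-3}|\nabla v||\nabla^2v|.
\]
We conclude with Lemma~\ref{lem:W}(ii).
\end{proof}

\section{Perturbations of the background}\label{sec:pert}

We construct exact solutions in $G$ whose gradient grows like $e^{ks}$, and whose potential (for $p>2$) or mean flux (for $p<2$) is prescribed in the thin layer $\Sigma_k$. In the proofs, $\delta$ is a small amplitude. The constants $C$ may depend on the data of the statement, but not on $k$, nor on $\delta$ until $\delta$ has been fixed.

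\subsection{A rescaling Lemma}

Let $x_0\in G_k$ and $s_0:=s(x_0)$. For $k$ large, $B(x_0,1/(4k))\subset G$, and $k|s-s_0|\le C_0$ on this ball. For a function $v$ on $G$, we define
\[
\hat v(y):=ke^{-ks_0}\,v(x_0+y/k),\qquad y\in B_{1/4}.
\]
By Lemma~\ref{lem:W}, $\|\hat W\|_{C^2(B_{1/4})}\le C_0$ and $|\nabla\hat W|\ge c_0$.

\begin{lemma}\label{lem:resc}
There exist $\delta_0,\gamma\in(0,1)$, depending only on $d,p,s_1,\theta_0$, with the following property. Let $U\in W^{1,p}(G)$ satisfy $|\Delta_pU|\le1$, and assume that $|\hat U-\hat W-a|\le\delta_0$ in $B_{1/4}$ for some $a\in\R$. Then
\[
\|\nabla\hat U\|_{C^{0,\gamma}(B_{1/8})}\le C_0\qquad\text{and}\qquad|\nabla\hat U-\nabla\hat W|\le\tfrac12|\nabla\hat W|\quad\text{in }B_{1/8}.
\]
\end{lemma}

\begin{proof}
We have $|\Delta_p\hat U|\le k^{-1}e^{-(p-1)ks_0}\le1$ and $|\hat U-a|\le C_0$. Theorem~\ref{th:reg} gives the first estimate. Interpolating between $C^0$ and $C^{1,\gamma}$, we get $|\nabla\hat U-\nabla\hat W|\le C_0\delta_0^{\gamma/(1+\gamma)}$ in $B_{1/8}$. This gives the second estimate for $\delta_0$ small.
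\end{proof}

\subsection{Prescribing the potential when $p>2$}

\begin{proposition}\label{prop:pot}
Let $p>2$ and $g\in C^\infty(\Sp)$. There exist a constant $C$ and, for all large $k$, a $p$-harmonic function $U_k$ in $G$ such that
\begin{equation}\label{eq:growth}
C^{-1}e^{ks}\le|\nabla U_k|\le Ce^{ks}\quad\text{in }G_k
\end{equation}
and $|U_k(x)-g(x/|x|)|\le C/k$ in $\Sigma_k$.
\end{proposition}

\begin{proof}
We view $g$ as a function of $(\theta,\sigma)$. With $\kappa:=\frac12\min(1,p-2)$, we define
\[
v_0:=\delta\,g(\Theta,\sigma),\qquad\psi:=\frac1k\big(s_1+2-T+e^{-\kappa kT}\big)\ge0.
\]
For $k$ large we have $\tau-\kappa k\ge c_0k$. Hence \eqref{eq:L} gives $|\cL v_0|\le C\delta e^{\tau s}$ and
\[
\cL\psi=-e^{(\tau+d)s}\beta\Big(\frac\tau k+\kappa(\tau-\kappa k)e^{-\kappa kT}\Big)\le-c_0e^{\tau s}\big(1+ke^{-\kappa ks}\big).
\]
Let $M\ge1$ and $v^\pm:=v_0\pm M\delta\psi$. Then $|\nabla v^\pm|+k^{-1}|\nabla^2v^\pm|\le CM\delta$. If $M\delta$ is small, \eqref{eq:taylor} yields
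\[
\pm\Delta_p(W+v^\pm)\le\delta e^{\tau s}\Big(C-c_0M\big(1+ke^{-\kappa ks}\big)+CM^2\delta\,ke^{-ks}\Big).
\]
We first choose $M$ large and then $\delta$ small, both independently of $k$, so that the right-hand side is non-positive.

Let $U$ be the $p$-harmonic function in $G$ such that $U-W-v_0\in W^{1,p}_0(G)$. By the comparison principle,
\[
|U-W-v_0|\le M\delta\psi\le C\delta/k\quad\text{in }G.
\]
For $x_0\in G_k$, it follows that $|\hat U-\hat W-\hat v_0(0)|\le C\delta$ in $B_{1/4}$. After decreasing $\delta$, Lemma~\ref{lem:resc} gives $\frac12|\nabla W|\le|\nabla U|\le\frac32|\nabla W|$ in $G_k$. We now fix $\delta$ and set $U_k:=U/\delta$. The estimate in $\Sigma_k$ holds because $|W|\le C_0/k$ there and $|\Theta-\theta|\le C_0/k$.
\end{proof}

\subsection{Prescribing the flux when $p<2$}

We fix a smooth non-decreasing function $\chi$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and we set $\chi_k(x):=\chi(ks)$. The mean inward flux of a vector field $X$ through the layer is the function on $Z$ defined by
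\begin{equation}\label{eq:meanflux}
\Phi_k[X](\omega):=\int_0^1(X\cdot\nabla\chi_k)(r\omega)\,r^{d-1}dr=\int_{1/k}^{2/k}k\chi'(ks)\,e^{(1-d)s}\,(X\cdot\es)(e^{-s}\omega)\,ds.
\end{equation}
By Lemma~\ref{lem:W} and the Arzel\`a--Ascoli theorem, there is a sequence $k\to\infty$ along which $\mu_k$ converges uniformly to a continuous function $\mu>0$. From now on, when $p<2$, the parameter $k$ runs through this sequence.

\begin{proposition}\label{prop:flux}
Let $1<p<2$, $f\in C^0(\overline{B_1})$, $\phi\in C^0(\Sp)$ and $\eta\in(0,1)$. There exist a constant $C$ and, for all large $k$, a solution $U_k$ of $-\Delta_pU_k=f$ in $G$ such that:
\begin{enumerate}[label=(\roman*)]
\item \eqref{eq:growth} holds, and $|U_k|\le C/k$ in $\Sigma_k$;
\item the sequence $\Phi_k[J(\nabla U_k)]$ is bounded in $L^\infty(Z)$, and each of its weak-$*$ limit points $\Phi$ satisfies $|\Phi-\phi|\le C_0\eta$ a.e. in $Z$.
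\end{enumerate}
\end{proposition}

\begin{proof}
\underline{Step 1.} \emph{An approximate solution.} We choose smooth functions $h(t,\vartheta,\sigma)$ and $g(\vartheta,\sigma)$ such that
\begin{equation}\label{eq:choice}
\big|(p-1)\mu(\theta)e^{ds}h(s,\theta,\sigma)+f\big|\le\eta\ \text{ in }G,\qquad\big|(2-p)\lambda\,\mu g-\phi\big|\le\eta\ \text{ in }Z.
\end{equation}
We define $v_0:=\frac\delta ke^{-\tau T}H(T,\Theta,\sigma)$, where
\[
H(t,\vartheta,\sigma):=g(\vartheta,\sigma)+\frac p{2(2-p)}\int_0^th(t',\vartheta,\sigma)\,dt'-\frac{2-p}{8(p-1)k}\,h(t,\vartheta,\sigma)\cos(2\lambda k\vartheta).
\]
In this proof the $O(\cdot)$ may depend on $g$ and $h$. On bounded sets, $H$ and its first derivatives are $O(1)$, as is $\Delta_\sigma H$, and the second derivatives of $H$ are $O(k)$. Since $-\tau=(2-p)k+O(1)$, $\lambda k\Theta=\alpha$ and $p^2\lambda^2=4(p-1)^2$, we have at the point $(T,\Theta,\sigma)$
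\[
H_{tt}-\tau H_t+\frac{p^2}{4(p-1)}H_{\vartheta\vartheta}=kh\Big(\frac p2+\frac{2-p}2\cos2\alpha\Big)+O(1)=kqh+O(1).
\]
We apply \eqref{eq:L}, using the identities
\begin{equation}\label{eq:conj}
(\partial_t^2+\tau\partial_t)(e^{-\tau t}H)=e^{-\tau t}(H_{tt}-\tau H_t),\qquad e^{\tau(s-T)}\beta q=(p-1)\mu_k.
\end{equation}
This gives $\cL v_0=\delta(p-1)\mu_ke^{ds}h(T,\Theta,\sigma)+O(\delta/k)$. By \eqref{eq:choice}, for $k$ large,
\begin{equation}\label{eq:resid}
|\cL v_0+\delta f|\le2\eta\delta\quad\text{in }G.
\end{equation}

\underline{Step 2.} \emph{Barriers.} Let $\kappa:=\frac12\min(2-p,p-1)$. For constants $M_0,M\geq1$ with $M\delta\le1$, we set
\[
\psi:=\frac1ke^{-\tau T}\Big(M_0\eta\,(s_1+2-T)+M\delta e^{-\kappa kT}\Big)\ge0.
\]
For $k$ large we have $\tau+\kappa k\le-c_0k$. Hence \eqref{eq:L} and \eqref{eq:conj} give
\[
\cL\psi=e^{ds-\tau m}\beta\Big(\frac\tau kM_0\eta+M\delta\kappa(\tau+\kappa k)e^{-\kappa kT}\Big)\le-c_0\big(M_0\eta+M\delta ke^{-\kappa ks}\big).
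\]
We fix $M_0$, depending only on $d,p,s_1,\theta_0$, such that $c_0M_0\ge2$. Each of the functions $v=v_0$ and $v=v^\pm:=v_0\pm\delta\psi$ satisfies
\[
k|v|+|\nabla v|+k^{-1}|\nabla^2v|\le C\delta e^{(2-p)ks},
\]
with $C$ independent of $M$. As $2-p<1$, we may apply \eqref{eq:taylor} for $\delta$ small, and we obtain
\begin{equation}\label{eq:quad}
|\Delta_p(W+v)-\cL v|\le C\delta^2ke^{(1-p)ks}\le C\delta^2ke^{-\kappa ks}.
\end{equation}
Together with \eqref{eq:resid}, this gives
\[
\pm\big(\Delta_p(W+v^\pm)+\delta f\big)\le(C-c_0M)\,\delta^2ke^{-\kappa ks}\le0
\]
once $M$ is fixed large enough and $\delta$ is small.

Let $U$ solve $-\Delta_pU=\delta f$ in $G$, with $z:=U-W-v_0\in W^{1,p}_0(G)$. By the comparison principle,
\begin{equation}\label{eq:z}
|z|\le\delta\psi\le\frac\delta k\,e^{(2-p)ks}\,(C_0\eta+C\delta).
\end{equation}
In particular $|\hat U-\hat W|\le C\delta$ in $B_{1/4}$, for every $x_0\in G_k$. For $\delta$ small, Lemma~\ref{lem:resc} applies and gives $\frac12|\nabla W|\le|\nabla U|\le\frac32|\nabla W|$ in $G_k$. Moreover $|U|\le C/k$ in $\Sigma_k$.

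\medskip
\underline{Step 3.} \emph{The gradient of $z$ in the layer.} Let $x_0\in\Sigma_k$. We have $\dv(\hat A\nabla\hat z)=\Delta_p\hat U-\Delta_p(\hat W+\hat v_0)$, where
\[
\hat A:=\int_0^1J'\big((1-t)\nabla(\hat W+\hat v_0)+t\nabla\hat U\big)\,dt.
\]
By Lemma~\ref{lem:resc} and the bound $\|\hat v_0\|_{C^2}\le C\delta$, the argument of $J'$ stays within $\frac12|\nabla\hat W|$ of $\nabla\hat W$ in $B_{1/8}$, for $\delta$ small. Thus $\hat A$ is uniformly elliptic and of class $C^{0,\gamma}$ there, with bounds that depend only on $d,p,s_1,\theta_0$. By \eqref{eq:resid}, \eqref{eq:quad} and \eqref{eq:z},
\[
|\hat z|+|\dv(\hat A\nabla\hat z)|\le\delta(C_0\eta+C\delta).
\]
Theorem~\ref{th:schauder} gives $|\nabla z|\le\delta(C_0\eta+C\delta)$ in $\Sigma_k$. Since $|\nabla v_0|\le C\delta$ in $\Sigma_k$, Taylor's formula yields
\begin{equation}\label{eq:fluxU}
\big|J(\nabla U)-J(\nabla W)-A\nabla v_0\big|\le\delta(C_0\eta+C\delta)\quad\text{in }\Sigma_k.
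\end{equation}
We now fix $\delta$ so small that $C\delta\le\eta$ in \eqref{eq:fluxU}, and we set $U_k:=\delta^{-1/(p-1)}U$. Then $-\Delta_pU_k=f$, $J(\nabla U_k)=\delta^{-1}J(\nabla U)$, and (i) holds.

\medskip
\underline{Step 4.} \emph{The mean flux.} By \eqref{eq:gradW}, $\Phi_k[J(\nabla W)]$ is equal to $\rho^{p-1}\cos\alpha$ times a bounded sequence of numbers. The function $\rho^{p-1}\cos\alpha$ is bounded, and an integration by parts in \eqref{eq:fluxW} shows that it tends to zero in the sense of distributions. Hence $\Phi_k[J(\nabla W)]\to0$ weakly-$*$.

In $\Sigma_k$ we have $T=O(1/k)$, so that $H(T,\Theta,\sigma)=g(\theta,\sigma)+O(1/k)$. By Lemma~\ref{lem:L}(i) and the relation $1/q=\frac2p\Theta'+O(1/k)$,
\[
\delta^{-1}A\nabla v_0\cdot\es=(2-p)\,g\,e^{-\tau m}\beta+O(1/k)=(2-p)\lambda\,\mu_k\,g\,\Theta'+O(1/k)\quad\text{in }\Sigma_k.
\]
Since $\Theta'$ is bounded and $\Theta\to\theta$ uniformly, $\Theta'\to1$ weakly-$*$. Therefore $\delta^{-1}\Phi_k[A\nabla v_0]$ converges weakly-$*$ to $(2-p)\lambda\mu g$. Point (ii) now follows from \eqref{eq:fluxU} and \eqref{eq:choice}.
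\end{proof}

\section{Filling a ball: proof of Proposition~\ref{prop:fill}}\label{sec:fill}

Similarities preserve the form of the equation and (A1). We may thus assume that $B=B_1$ and that the diameter lies on the $x_1$-axis. By compactness, we can choose $s_1$ and $\theta_0$ such that
\[
\overline D\cap\overline B\subset\{0\le s<s_1,\ 2\theta_0<\theta<\pi-2\theta_0\}.
\]
Let $N$ be an open neighbourhood of $\overline D\setminus B$ such that $u$ is a solution near the compact set $\overline N$. For $k$ large, $\overline D\cap\{|x|\ge e^{-2/k}\}\subset N$.

In each of the two cases below, we glue $u$ and $U_k$ into a Lipschitz function $\tilde u$. We then let $u_k$ be the solution in $D$ such that $w:=u_k-\tilde u\in W^{1,p}_0(D)$, and we extend $w$ by zero. The functions $(1-\chi_k)w$ and $\chi_kw$ have compact support in $N$ and in $G$ respectively. Following \cite{Wolf}, we estimate $w$ through its energy relative to $\tilde u$:
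\begin{equation}\label{eq:I}
I_k:=\int_D\big(J(\nabla\tilde u+\nabla w)-J(\nabla\tilde u)\big)\cdot\nabla w=\langle f,w\rangle-\int_DJ(\nabla\tilde u)\cdot\nabla w.
\end{equation}
By \eqref{eq:mono},
\begin{equation}\label{eq:coer}
I_k\ge c_p\int_D\big(|\nabla\tilde u|+|\nabla w|\big)^{p-2}|\nabla w|^2.
\end{equation}
Let $\eta\in(0,1)$. Below, $C$ is independent of $k$, while $C_1$ is independent of both $k$ and $\eta$.

\subsection{The case $p>2$}

Near $\overline D\cup\overline N$ we write $f=-\dv F$ with $F\in L^{p'}$. The field $J(\nabla u)-F$ is divergence-free near $\overline N$. By mollification, we find $\bar u,\bar F,X$, smooth and compactly supported in $\R^d$, such that $\dv X=0$ in $N$ and
\[
\|\bar u-u\|_{W^{1,p}(D\setminus\overline B)}+\|F-\bar F\|_{L^{p'}(D)}+\|\bar F+X-J(\nabla\bar u)\|_{L^{p'}(D\setminus\overline B)}\le\eta.
\]
Let $U_k$ be given by Proposition~\ref{prop:pot} with $g=\bar u|_\Sp$, and let
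\[
\tilde u:=(1-\chi_k)\bar u+\chi_kU_k.
\]
Since $|U_k-\bar u|\le C/k$ in $\Sigma_k$, we have $|\nabla\tilde u|\le C$ in $D\cap\{s\le2/k\}$. We add to \eqref{eq:I} the identity
\[
\int X\cdot\nabla\big((1-\chi_k)w\big)+\int J(\nabla U_k)\cdot\nabla(\chi_kw)=0
\]
and obtain
\begin{align*}
I_k={}&\int_D(F-\bar F)\cdot\nabla w+\int_D\Big[\bar F+(1-\chi_k)X+\chi_kJ(\nabla U_k)-J(\nabla\tilde u)\Big]\cdot\nabla w\\
&+\int_{\Sigma_k}w\,\big(J(\nabla U_k)-X\big)\cdot\nabla\chi_k.
\end{align*}
The bracket equals $\bar F+X-J(\nabla\bar u)$ outside $B$. It is bounded by $C$ in $D\cap B$, because it reduces to $\bar F$ where $s\ge2/k$. The last integral is at most $Ck\int_{\Sigma_k}|w|$. As $w$ vanishes for $s\ge s_1$, integration along the radii gives $k\int_{\Sigma_k}|w|\le C\int_B|\nabla w|$. Therefore
\begin{equation}\label{eq:Ibound}
I_k\le\eta\|\nabla w\|_{L^p(D)}+C\int_B|\nabla w|.
\end{equation}

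We now use both parts of the energy \eqref{eq:energy}. By \eqref{eq:coer} and \eqref{eq:growth},
\[
\int_D|\nabla w|^p\le C_1I_k,\qquad\int_{\{s\ge2/k\}}e^{(p-2)ks}|\nabla w|^2\le CI_k.
\]
The shell $\{0<s<2/k\}$ has measure at most $C/k$, and $\int_Be^{-(p-2)ks}dx\le C/k$. H\"older's inequality thus gives
\[
\int_B|\nabla w|\le Ck^{-1/p'}I_k^{1/p}+Ck^{-1/2}I_k^{1/2}.
\]
Inserting this in \eqref{eq:Ibound} and using Young's inequality, we find $I_k\le C_1\eta^{p'}+C/k$. Since $u_k=\bar u+w$ in $D\setminus\overline B$, the Poincar\'e inequality in $D$ yields
\[
\limsup_{k\to\infty}\|u_k-u\|_{W^{1,p}(D\setminus\overline B)}\le\eta+C_1\eta^{1/(p-1)}.
\]
As $\eta$ is arbitrary, Proposition~\ref{prop:fill} is proved for $p>2$.

\subsection{The case $1<p<2$}

Here $u$ is of class $C^1$. We fix $\bar u\in C^1_c(\R^d)$ equal to $u$ in $N$. Let $U_k$ be given by Proposition~\ref{prop:flux} with $\phi:=J(\nabla\bar u)\cdot\es$ on $\Sp$, and let
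\[
\tilde u:=\bar u+\chi_kU_k.
\]
By Proposition~\ref{prop:flux}(i), $|\nabla\tilde u|\le Ce^{ks}$ in $D\cap B$. We test the equation of $u$ with $(1-\chi_k)w$ and that of $U_k$ with $\chi_kw$. Then \eqref{eq:I} becomes
\[
I_k=\int_D\Big[(1-\chi_k)J(\nabla\bar u)+\chi_kJ(\nabla U_k)-J(\nabla\tilde u)\Big]\cdot\nabla w+\int_{\Sigma_k}w\,\big(J(\nabla U_k)-J(\nabla\bar u)\big)\cdot\nabla\chi_k.
\]
The bracket vanishes where $s\le1/k$ and is bounded in $\Sigma_k$. Where $s\ge2/k$, it is at most $Ce^{(p-2)ks}$ by \eqref{eq:lip} and \eqref{eq:growth}. In the last integral, we replace $w(r\omega)$ by the trace $w(\omega)$, at a cost of at most $C\int_{\{0<s<2/k\}}|\nabla w|$. With
\[
\Psi_k:=\Phi_k[J(\nabla U_k)]-\Phi_k[J(\nabla\bar u)],
\]
we arrive at
\[
I_k\le C\int_Be^{(p-2)ks}|\nabla w|+\int_Zw\,\Psi_k.
\]
We apply \eqref{eq:young} with $a=e^{ks}$ and $t=|\nabla w|$. In view of \eqref{eq:coer}, the first term on the right is at most $\frac12I_k+C\int_Be^{(p-2)ks}dx\le\frac12I_k+C/k$. Hence
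\begin{equation}\label{eq:Ibound2}
I_k\le\frac Ck+2\int_Zw\,\Psi_k.
\end{equation}
Since $\Phi_k[J(\nabla\bar u)]\to\phi$ uniformly, the sequence $\Psi_k$ is bounded in $L^\infty(Z)$, and its weak-$*$ limit points are bounded by $C_0\eta$.

Let $y_k:=\|\nabla w\|_{L^p(D\setminus\overline B)}$. The function $w$ vanishes outside a fixed ball. Integration along outgoing rays therefore gives
\begin{equation}\label{eq:trace}
\|w\|_{L^1(\Sp)}+\|w\|_{L^p(D\setminus\overline B)}\le C_1y_k.
\end{equation}
Outside $B$ we have $\tilde u=\bar u$. H\"older's inequality with exponents $2/p$ and $2/(2-p)$, together with \eqref{eq:coer}, gives
\begin{equation}\label{eq:yk}
y_k^2\le C_1I_k\,\big\||\nabla\bar u|+|\nabla w|\big\|_{L^p(D\setminus\overline B)}^{2-p}\le C_1I_k\,(1+y_k)^{2-p}.
\end{equation}
By \eqref{eq:Ibound2}--\eqref{eq:yk}, $y_k^2\le C(1+y_k)^{3-p}$. As $3-p<2$, the sequence $y_k$ is bounded.

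The trace operator from $W^{1,p}(B_2\setminus\overline B)$ to $L^1(\Sp)$ is compact. Along a subsequence, we may thus assume that $y_k\to y$, that the traces of $w$ converge in $L^1(\Sp)$, and that $\Psi_k$ converges weakly-$*$. Then \eqref{eq:Ibound2} and \eqref{eq:trace} give $\limsup I_k\le C_1\eta y$, and \eqref{eq:yk} gives
\[
y\le C_1\eta(1+y)^{2-p}.
\]
Since $2-p<1$, this implies $y\le C_1\eta$. Finally, $u_k-u=w$ in $D\setminus\overline B$. By \eqref{eq:trace}, $\|u_k-u\|_{W^{1,p}(D\setminus\overline B)}\le C_1\eta$ for some $k$. As $\eta$ is arbitrary, Proposition~\ref{prop:fill} is proved. \qed

\section{Moving the holes: proof of Theorem~\ref{th:runge}}\label{sec:push}

\subsection{Preliminary Lemmas}

We fix $K$ and $u$ as in Theorem~\ref{th:runge}. We call a compact set $E$ with $K\subset E\subset\Omega$ \emph{reachable} if, for every $\varepsilon>0$, there is a solution $v$ near $E$ such that $\|v-u\|_K<\varepsilon$. A compact subset of a reachable set is reachable, provided it contains $K$. In the following lemmas, $E$ is any compact set with $K\subset E\subset\Omega$.

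\begin{lemma}\label{lem:needle}
Let $B$ be a ball such that $\overline B\subset\Omega\setminus K$ and such that some closed diameter of $B$ is disjoint from $E$. If $E\setminus B$ is reachable, so is $E$.
\end{lemma}

\begin{proof}
Let $v$ be a solution in an open set $N\supset E\setminus B$, with $\|v-u\|_K<\varepsilon$. A small enough open neighbourhood $D$ of $E$ satisfies $\overline D\subset N\cup B$, and $\overline D$ misses the diameter. Proposition~\ref{prop:fill} provides solutions $v_n$ in $D$ that converge to $v$ in $W^{1,p}(D\setminus\overline B)$. The open set $D\setminus\overline B$ contains $K$. Hence $\|v_n-v\|_K\to0$; when $f$ is locally bounded, this uses Theorem~\ref{th:reg} and the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{lemma}\label{lem:push}
Assume that $\overline{B(x,2r)}\subset\Omega\setminus K$ and that $E\setminus B(x,r)$ is reachable. Then:
\begin{enumerate}[label=(\roman*)]
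\item $E\setminus B(x,r')$ is reachable for every $r'\in(0,r)$;
\item $E$ is reachable.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By iteration, it is enough to treat $r'=\frac{15}{16}r$. Let $E':=E\setminus B(x,r')$. The compact shell $\{r'\le|y-x|\le r\}$ is covered by finitely many balls
\[
B^j:=B\big(x+\tfrac78r\omega_j,\tfrac14r\big),\qquad\omega_j\in\Sp,\quad1\le j\le n.
\]
Their closures lie in $B(x,2r)$. Since $d\ge2$, each $B^j$ has a diameter orthogonal to $\omega_j$. Its points are at distance at most $\frac{\sqrt{53}}8r<r'$ from $x$, so it is disjoint from $E'$. The set $E'\setminus(B^1\cup\dots\cup B^n)$ is contained in $E\setminus B(x,r)$, hence reachable. Applying Lemma~\ref{lem:needle} $n$ times, we conclude that $E'$ is reachable.

(ii) By (A2), the component of $\Omega\setminus K$ that contains $x$ also contains a point $y\notin E$. We join $x$ to $y$ by a path in this component. We take $r_1\in(0,r)$ so small that $B(y,r_1)\cap E=\emptyset$ and that the closed balls of radius $2r_1$ centered on the path lie in $\Omega\setminus K$. Let $x=x_0,x_1,\dots,x_n=y$ be points of the path with $|x_{j+1}-x_j|<r_1/2$.

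By (i), $E\setminus B(x_0,r_1)$ is reachable. If $E\setminus B(x_j,r_1)$ is reachable, then so is $E\setminus B(x_j,r_1/2)$, again by (i), and so is its subset $E\setminus B(x_{j+1},r_1)$. By induction, $E=E\setminus B(y,r_1)$ is reachable.
\end{proof}

\subsection{Proof of Theorem~\ref{th:runge}}

\underline{Step 1.} \emph{Every compact set $E$ with $K\subset E\subset\Omega$ is reachable.} Let $N\supset K$ be an open set in which $u$ is a solution. We cover the compact set $E\setminus N$ by finitely many balls $B(x_j,r_j)$ with $\overline{B(x_j,2r_j)}\subset\Omega\setminus K$. The set $E\setminus\bigcup_jB(x_j,r_j)$ is reachable, since $u$ itself is a solution near it. Lemma~\ref{lem:push}(ii) removes the balls one after the other.

\medskip
\underline{Step 2.} \emph{Exhaustion.} For an open set $V$ and $R>0$, let
\begin{equation}\label{eq:exh}
V_R:=\big\{x\in V:\ |x|\le R,\ \operatorname{dist}(x,\R^d\setminus V)\ge1/R\big\}.
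\end{equation}
This set is compact, and no component of $V\setminus V_R$ is relatively compact in $V$. Indeed, from a point of $V\setminus V_R$ one can go to $\partial V$ or to infinity without meeting $V_R$, by moving either radially outwards or towards a nearest point of $\R^d\setminus V$.

Choose $R$ with $K\subset\Omega_R$. Set $K_0:=K$, $u_0:=u$ and $K_j:=\Omega_{R+j}$ for $j\ge1$. Each $K_j$ satisfies (A2). Step 1, applied to $K_j$ and $u_j$, provides inductively a solution $u_{j+1}$ near $K_{j+1}$ such that
\[
\|u_{j+1}-u_j\|_{K_j}<2^{-j-1}\varepsilon.
\]
The interiors of the $K_j$ exhaust $\Omega$. Hence $u_j$ converges in $W^{1,p}_\loc(\Omega)$ to a function $v$, and in $C^1_\loc(\Omega)$ if $f$ is locally bounded. Since $J(\nabla u_j)\to J(\nabla v)$ in $L^{p'}_\loc(\Omega)$, the function $v$ is a solution in $\Omega$. By construction, $\|v-u\|_K<\varepsilon$. \qed

\section{Consequences: proof of Theorem~\ref{th:pairs} and of the Corollaries}\label{sec:cons}

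\begin{proof}[Proof of Theorem~\ref{th:pairs}]
Assume (ii). By Theorem~\ref{th:runge}, it suffices to check that $K:=V_R$, defined by \eqref{eq:exh}, satisfies (A2) for every $R$. Suppose that $O$ is a component of $\Omega\setminus K$ with $O\Subset\Omega$. Then $\partial O\subset K\subset V$. The set $O\setminus V=\overline O\setminus V$ is therefore compact and relatively open in $\Omega\setminus V$. It is thus a union of compact components of $\Omega\setminus V$, and it is empty by (ii). Hence $\overline O\subset V$, and $O$ is a component of $V\setminus V_R$ that is relatively compact in $V$. We have seen that this is impossible.

Conversely, assume that $\Omega\setminus V$ has a compact component. By the theorem of \v Sura-Bura \cite[Chapter 13]{Remmert}, this component lies in a compact set $Y$ that is relatively open in $\Omega\setminus V$. We can then choose $\varphi\in C^\infty_c(\Omega)$, equal to $1$ near $Y$, such that $\operatorname{supp}\nabla\varphi\subset V$. Let $x_0\in Y$, and let $u$ be a radial function about $x_0$ with $J(\nabla u)=(x-x_0)/|x-x_0|^d$. It is $p$-harmonic in $V$, and
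\[
\int J(\nabla u)\cdot\nabla\varphi=-|\Sp|\ne0.
\]
The same integral vanishes for every $p$-harmonic function in $\Omega$, and it is continuous for the topology of $C^1_\loc(V)$. Hence (i) fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:solv}]
Let $K$ be a point of $\Omega$, so that (A2) holds. We obtain a solution near $K$ by solving a Dirichlet problem in a small ball. Theorem~\ref{th:runge} then provides a solution in $\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:patch}]
Let $u$ be $p$-harmonic near $K$. We extend it by zero near the compact set $\partial\Omega\setminus\Gamma$, which is disjoint from $K$. The complement of $K\cup(\partial\Omega\setminus\Gamma)$ in $\R^d$ is connected and unbounded. Theorem~\ref{th:runge} therefore gives an entire $p$-harmonic function $v$ with $|v-u|<\varepsilon$ on $K$ and $|v|<\varepsilon$ on $\partial\Omega\setminus\Gamma$. The set $\partial\Omega\cap\{|v|\ge\varepsilon\}$ is a compact subset of $\Gamma$. Let $\zeta\in C^\infty_c(\Gamma)$ be equal to $1$ on this set, with $0\le\zeta\le1$. By the comparison principle, the $p$-harmonic function in $\Omega$ with boundary values $\zeta v$ differs from $v$ by at most $\varepsilon$. It thus differs from $u$ by at most $2\varepsilon$ on $K$.
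\end{proof}

\appendix

\section{Classical results and technical inequalities}\label{sec:app}

There exist $c_p,C_p>0$ such that, for all $\xi,\zeta\in\R^d$ not both zero,
\begin{align}
\big(J(\xi+\zeta)-J(\xi)\big)\cdot\zeta&\ge c_p\,(|\xi|+|\zeta|)^{p-2}|\zeta|^2,\label{eq:mono}\\
|J(\xi+\zeta)-J(\xi)|&\le C_p\,(|\xi|+|\zeta|)^{p-2}|\zeta|,\label{eq:lip}
\end{align}
see \cite{Lindqvist}. In any bounded open set $D$, the Dirichlet problem with boundary values in $W^{1,p}(D)$ and source in $W^{-1,p'}(D)$ has a unique solution, obtained by minimization. We use the comparison principle in the following form: if $u,v\in W^{1,p}(D)$, $-\Delta_pu\le-\Delta_pv$ and $(u-v)_+\in W^{1,p}_0(D)$, then $u\le v$. It follows from \eqref{eq:mono} by testing with $(u-v)_+$.

\begin{theorem}[\cite{Serrin,DiB,Tolksdorf}]\label{th:reg}
Let $u\in W^{1,p}_\loc(B_{2r})$ satisfy $\|u\|_{L^p(B_{2r})}+\|\Delta_pu\|_{L^\infty(B_{2r})}\le M$. Then $\|u\|_{C^{1,\gamma}(B_r)}\le C$, where $\gamma\in(0,1)$ and $C$ depend only on $d,p,r,M$.
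\end{theorem}

\begin{theorem}[{\cite[Theorem 8.32]{GT}}]\label{th:schauder}
Let $A\in C^{0,\gamma}(B_{2r})$ be uniformly elliptic, and let $z\in C^{1,\gamma}(B_{2r})$ be such that $\dv(A\nabla z)\in L^\infty(B_{2r})$. Then
\[
\|\nabla z\|_{L^\infty(B_r)}\le C\big(\|z\|_{L^\infty(B_{2r})}+\|\dv(A\nabla z)\|_{L^\infty(B_{2r})}\big),
\]
where $C$ depends only on $d,\gamma,r$, the ellipticity of $A$ and $\|A\|_{C^{0,\gamma}}$.
\end{theorem}

\begin{lemma}
Let $1<p<2$ and $\varepsilon>0$. There exists $C=C(p,\varepsilon)$ such that, for all $a\ge1$ and $t\ge0$,
\begin{equation}\label{eq:young}
a^{p-2}t\le\varepsilon\,(a+t)^{p-2}t^2+Ca^{p-2}.
\end{equation}
\end{lemma}

\begin{proof}
If $t\le a$, then $(a+t)^{p-2}\ge2^{p-2}a^{p-2}$, and we use $t\le2^{p-2}\varepsilon t^2+C$. If $t>a$, then $(a+t)^{p-2}t^2\ge2^{p-2}t^p$. Young's inequality gives $a^{p-2}t\le2^{p-2}\varepsilon t^p+Ca^{(p-2)p'}$, and $a^{(p-2)p'}\le a^{p-2}$.
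\end{proof}

\end{document}
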